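\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmaa}{Theorem A$'$}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\begin{document}
\title{Positive Lyapunov Exponents over the Skew-Shift at All Frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Sorets--Spencer theorem for the skew-shift on $\T^d$, $d\geq2$, with no condition on the frequency. If a real analytic potential $v$ on $\T^d$ is nonconstant on every fiber, then the Lyapunov exponent equals $\int\ln|E-\lambda v|+O(\lambda^{-c})$, uniformly in the energy and in the frequency. For an arbitrary analytic $v$ the same holds when $E/\lambda$ stays away from the values that $v$ takes identically on some fiber. In this regime the exponent is jointly continuous at every irrational frequency. These results follow from a two-step criterion for analytic $SL(2,\C)$ cocycles, which also applies to Szeg\H o cocycles.
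\end{abstract}
\maketitle

\section{\textbf{Introduction}}

Over a translation of the torus, a large analytic potential produces a positive Lyapunov exponent, and the required size does not depend on the translation. This paper is about the same question for the skew-shift. We begin with the definitions.

\subsection{\textbf{Cocycles over the skew-shift}}
Let $\T=\R/\Z$ and $d\geq2$. The skew-shift with frequency $\alpha\in\T$ is
$$T=T_\alpha:\T^d\to\T^d,\qquad T(x_1,\dots,x_d)=(x_1+\alpha,\ x_2+x_1,\ \dots,\ x_d+x_{d-1}).$$
For $z\in\C$, we write $x+z$ for the point obtained by adding $z$ to the last coordinate of $x$. Then $T(x+z)=Tx+z$. The circle $\{x+\theta:\theta\in\T\}$ is the \emph{fiber} through $x$. Given a continuous map $A:\T^d\to SL(2,\C)$, put $A_n(x)=A(T^{n-1}x)\cdots A(x)$. The Lyapunov exponent is
$$L(\alpha,A)=\lim_{n\to\infty}\frac1n\int_{\T^d}\ln\|A_n(x)\|\,dx .$$
The limit exists by subadditivity for every $\alpha$, rational or not.

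\subsection{\textbf{Schr\"odinger cocycles at large coupling}}
The eigenvalue equation of the operator
$$(H_{\lambda,\alpha,x}\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda v(T^nx)\psi_n$$
on $\ell^2(\Z)$ is described by the cocycle
$$A^{(E-\lambda v)}(x)=\begin{pmatrix}E-\lambda v(x)&-1\\1&0\end{pmatrix}.$$
We recall the results on positivity that are closest to ours.

\subsubsection{\bf Translations}
Herman \cite{herman} treated trigonometric polynomials, and Sorets and Spencer \cite{sorets} treated all nonconstant analytic potentials on the circle. For translations of $\T^d$, positivity is due to Bourgain and Goldstein \cite{bg} in the Diophantine case and to Bourgain \cite{bourgain} in general. The theorems in \cite{herman,sorets,bourgain} are \emph{nonperturbative}: the threshold for $\lambda$ does not depend on the frequency. On the circle, Han and Marx \cite{hanmarx} obtained large coupling asymptotics with a power saving at all irrational frequencies, improving a theorem of Duarte and Klein.

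\subsubsection{\bf The skew-shift with Diophantine frequency}
Bourgain, Goldstein and Schlag \cite{bgs} proved positivity at all energies for nonconstant analytic $v$ on $\T^2$ and large $\lambda$. There are extensions to Gevrey potentials by Klein \cite{klein} and to vector frequencies by Wang, Peng and Piao \cite{wpp}, and an effective version by Han, Lemm and Schlag \cite{hls}. These arguments are perturbative. They need a Diophantine condition, and the threshold depends on its constants.

\subsubsection{\bf The skew-shift with arbitrary frequency}
Kr\"uger \cite{kruger} and Shamis and Spencer \cite{shamis} obtain positivity outside a small set of energies. Bounds at all energies are available for potentials of special form. Herman's method applies when $v$ is a trigonometric polynomial of positive degree in $x_d$. Tao \cite{tao} showed that the Sorets--Spencer method applies when $v$ depends on $x_d$ alone. For related work, including that of Chen and Tao on a class of Jacobi operators and the asymptotics of Liang and Fu for Gevrey potentials, we refer to the account in \cite[\S1.2]{wpp}.

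The methods of Herman and of Sorets and Spencer move $x_d$ into the complex plane, to a height where the potential dominates. In general there is no such height. For example, if
$$v(x_1,x_2)=\cos2\pi x_1+(2+\cos2\pi x_2)^{-1},$$
then for every $y$ the equation $v(x_1,iy)=0$ has a real solution $x_1$. The method of \cite{bourgain} does not carry over either. It uses that $A_n$ is holomorphic on a strip of fixed width in all variables, whereas over the skew-shift the width in $x_1$ shrinks like $n^{1-d}$.

Theorem A below gives a nonperturbative result for an explicit open and dense set of analytic potentials, which contains this example. To our knowledge, positivity at all energies for this set was not known at Liouville frequencies, even with a threshold depending on $\alpha$.

\subsection{\textbf{Szeg\H o cocycles}}
Let $0<\lambda<1$, $E\in\partial\D$, and $v=e^{2\pi ih}$ with $h:\T^d\to\T$ analytic. The Verblunsky coefficients $\lambda v(T^nx)$ give the cocycle
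$$A^{(E,\lambda v)}(x)=\frac1{\sqrt{1-\lambda^2}}\begin{pmatrix}\sqrt E&-\lambda\overline{v(x)}/\sqrt E\\-\lambda v(x)\sqrt E&1/\sqrt E\end{pmatrix}.$$
Here large coupling means $\lambda\to1$. Over circle rotations, Zhang \cite{zhang} proved uniform positivity in this regime, away from a finite set of pairs $(\alpha,E)$. Theorem A$'$ is a counterpart for the skew-shift.

\section{\textbf{Statement of main results}}

\subsection{\textbf{Schr\"odinger cocycles}}
For $v\in C^\omega(\T^d,\R)$, consider the compact set
$$\CF(v)=\{t\in\R:\ v\equiv t\text{ on some fiber}\}.$$

\begin{thma}
Let $v\in C^\omega(\T^d,\R)$ and $\epsilon>0$. There are $\lambda_0,c>0$, depending only on $v$ and $\epsilon$, such that
$$\Big|L(\alpha,A^{(E-\lambda v)})-\int_{\T^d}\ln|E-\lambda v(x)|\,dx\Big|\leq\lambda^{-c}$$
for all $\alpha\in\T$, all $\lambda\geq\lambda_0$, and all $E\in\R$ with $\operatorname{dist}(E/\lambda,\CF(v))\geq\epsilon$. On this set of parameters, $L$ is jointly continuous at each point where $\alpha$ is irrational.
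\end{thma}

If $\CF(v)$ is empty, then no energy is excluded.

\begin{corollary}\label{cor}
Let $v\in C^\omega(\T^d,\R)$ be nonconstant on every fiber. There is a constant $C=C(v)$ such that
$$L(\alpha,A^{(E-\lambda v)})\geq\ln\lambda-C\qquad\text{for all }(\alpha,E,\lambda)\in\T\times\R\times(0,\infty).$$
In particular, if $\lambda>e^C$, then $H_{\lambda,\alpha,x}$ has no absolutely continuous spectrum for any irrational $\alpha$ and any $x$.
\end{corollary}

\begin{proof}
The integral $\int\ln|t-v|$ is bounded below in $t\in\R$; see \eqref{sublevel}. So Theorem A gives the bound for $\lambda\geq\lambda_0$, and $L\geq0$ gives it for $\lambda<\lambda_0$. The last assertion follows from the Ishii--Pastur theorem, together with the theorem of Last and Simon that the absolutely continuous spectrum does not depend on $x$ when $T$ is minimal; see \cite{damanik}.
\end{proof}

\begin{remark}
The condition $\CF(v)=\varnothing$ is open, and it is also dense. Indeed, the Fourier coefficients of $v$ in $x_d$ of orders $1,\dots,d$ define a smooth map $\T^{d-1}\to\C^d$. Its image has measure zero, so after adding to $v$ almost any real trigonometric polynomial of degree $d$ in $x_d$, this map has no zero.

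For $d=2$, the set $\CF(v)$ is finite unless $v$ is independent of $x_2$, and that case is covered by \cite{sorets}. We do not treat values of $E/\lambda$ close to $\CF(v)$; see Section 6.
\end{remark}

\subsection{\textbf{Szeg\H o cocycles}}
For $v=e^{2\pi ih}$, let $\CF'(v)$ be the closed set of $(\alpha,E)\in\T\times\partial\D$ such that $Ev\circ T_\alpha+v$ vanishes identically on some fiber. This function is the one that governs the case of rotations in \cite{zhang}.

\begin{thmaa}
Let $\CC\subset\T\times\partial\D$ be compact and disjoint from $\CF'(v)$. There are $\lambda_0<1$ and $c>0$ such that, for $(\alpha,E)\in\CC$ and $\lambda_0\leq\lambda<1$,
$$\Big|L(\alpha,A^{(E,\lambda v)})+\frac12\ln(1-\lambda^2)-\int_{\T^d}\ln|Ev(T_\alpha x)+v(x)|\,dx\Big|\leq(1-\lambda)^c.$$
\end{thmaa}

\subsection{\textbf{A two-step criterion}}
Both theorems come from a statement about general cocycles. Fix $0<\rho\leq\frac12$ and $K\geq1$. We assume that $A$ extends holomorphically to $\Omega_\rho=\{z\in(\C/\Z)^d:\max_i|\Im z_i|<\rho\}$, and that
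\begin{equation}\label{hyp}
\sup_{\Omega_\rho}\ln\|A\|\leq S,\qquad
\inf_{x\in\T^d}\ \frac12\int_\T\ln\|A_2(x+\theta)\|\,d\theta\geq S-K .
\end{equation}
Set
$$g(x)=\int_\T\ln\frac{\|A_2(x+\theta)\|}{\|A(x+\theta)\|}\,d\theta.$$
By \eqref{hyp}, we have $S-2K\leq g\leq S$.

\begin{thmb}
There are $S_0,c>0$, depending only on $d,\rho,K$, with the following properties.
\begin{enumerate}
\item Let $(\alpha,A)$ satisfy \eqref{hyp} with $S\geq S_0$. Then for every $x\in\T^d$ and every power of two $N\geq e^S$,
$$\Big|\frac1N\int_\T\ln\|A_N(x+\theta)\|\,d\theta-\frac1N\sum_{j=0}^{N-1}g(T^jx)\Big|\leq e^{-cS}.$$
In particular, $|L(\alpha,A)-\int g|\leq e^{-cS}$.
\item Let $S_1\geq S_0$. On the set of pairs $(\alpha,A)$ satisfying \eqref{hyp} with some $S\in[S_0,S_1]$, with the $C^0$ topology on $A$, the function $L$ is continuous wherever $\alpha$ is irrational.
\end{enumerate}
\end{thmb}

\subsection{\textbf{Outline and conventions}}
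Section 3 bounds the growth lost when blocks of matrices are multiplied. Section 4 divides orbit segments into fast and slow ones. Section 5 proves Theorem B and deduces Theorems A and A$'$. Section 6 lists what remains open.

From now until the end of Section 5.2, we assume \eqref{hyp}. The constants $C,c>0$ may change from line to line. They and all exponents depend only on $d,\rho,K$, and $S$ is taken large after they are fixed. A \emph{scale} is a power of two. The letters $m,m',n,n',M,N$ denote scales, and sums over these letters run over scales. For real $t$, $\|t\|$ is the distance from $t$ to $\Z$.

We adjoin the coordinate $x_0=\alpha$, so that $T$ becomes a linear map of $\T^{d+1}$. The coordinates of $T^jx$ are then
\begin{equation}\label{orbit}
x_i(j)=\sum_{l=0}^i\binom jl x_{i-l},\qquad0\leq i\leq d.
\end{equation}

\section{\textbf{Cone fields and subharmonicity}}

Put
$$u_n(x)=\frac1n\ln\|A_n(x)\|,\qquad\ell_n(x)=\int_\T u_n(x+\theta)\,d\theta,$$
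$$\eta_n(x)=\int_\T|u_n(x+\theta)-\ell_n(x)|\,d\theta,\qquad p_n(x)=\big|\{\theta\in\T:u_n(x+\theta)<0.95S\}\big|.$$
When $x$ is understood, we call $A_n(T^jx+\cdot)$ the \emph{block} of length $n$ at $j$.

The function $z\mapsto u_n(x+z)$ is subharmonic on $|\Im z|<\rho$ and takes values in $[0,S]$. Hence its $k$th Fourier coefficient on $\T$ is $O(S/|k|)$ \cite[Corollary 4.7]{bourgainbook}. Also, its mean over the circle $\Im z=y$ is convex in $y$, so that
\begin{equation}\label{convex}
\Big|\int_\T u_n(x+\theta+iy)\,d\theta-\ell_n(x)\Big|\leq CS|y|,\qquad|y|\leq\rho/2.
\end{equation}
Finally, since $\|A^{-1}\|=\|A\|$, we have
\begin{equation}\label{almost}
|u_n(T^jx)-u_n(x)|\leq2S|j|/n,\qquad|\eta_n(T^jx)-\eta_n(x)|\leq4S|j|/n.
\end{equation}

\subsection{\textbf{The avalanche principle}}
The next lemma is the avalanche principle of Goldstein and Schlag \cite{gs}, in its known form with no limit on the number of factors (see \cite{dk}). We include a proof by polar decomposition and an invariant cone, as in \cite[Lemma 11]{zhang}.

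\begin{lemma}\label{ap}
Let $\mu$ be large and let $B_1,\dots,B_r\in SL(2,\C)$ satisfy
$$\|B_i\|\geq\mu,\qquad w_i:=\ln\frac{\|B_{i+1}\|\|B_i\|}{\|B_{i+1}B_i\|}\leq\frac14\ln\mu.$$
Then $\ln\|B_r\cdots B_1\|=\sum_{i\leq r}\ln\|B_i\|-\sum_{i<r}w_i+O(r/\mu)$.
\end{lemma}

\begin{proof}
Write $B_i=\|B_i\|U_i\Sigma_iV_i$, where $U_i,V_i$ are unitary and $\Sigma_i=\operatorname{diag}(1,\|B_i\|^{-2})$. Let $c_i$ be the upper left entry of $W_i=V_{i+1}U_i$. Then $e^{-w_i}=|c_i|+O(\mu^{-2})$. So $|c_i|\geq\frac12\mu^{-1/4}$ and $\ln|c_i|=-w_i+O(1/\mu)$.

The matrix $\Sigma_{i+1}W_i$ preserves the cone $|\xi_2|\leq\mu^{-3/2}|\xi_1|$, and on this cone it multiplies $\xi_1$ by $c_i(1+O(1/\mu))$. Let $\Pi=\Sigma_rW_{r-1}\cdots\Sigma_2W_1$. Both $\Pi e_1$ and $\Pi(e_1+\mu^{-3/2}e_2)$ then have norm $e^{O(r/\mu)}\prod|c_i|$. Thus the first column of $\Pi\Sigma_1$ has norm $e^{O(r/\mu)}\prod|c_i|$, and the second has norm at most $2\mu^{-1/2}e^{Cr/\mu}\prod|c_i|$. It follows that $\|\Pi\Sigma_1\|=e^{O(r/\mu)}\prod|c_i|$.
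\end{proof}

We apply the lemma to consecutive blocks of length $n$, with $\mu=e^{0.9nS}$. Its hypotheses hold wherever $u_n\geq0.9S$ for each block and $u_{2n}\geq0.9S$ for each pair of neighboring blocks.

\subsection{\textbf{The set where a block is small}}
Let $K_1=4K+1$. If $\ell_n(x)\geq S-K_1$, then $\eta_n(x)\leq2K_1$, because $u_n\leq S$. The following lemma is a version, in the complex domain, of the splitting lemma of \cite[Lemma 2.3]{bgs}.

\begin{lemma}\label{cartan}
There is $\gamma\in(0,1)$ with the following property. Suppose that $\ell_n(x)\geq S-K_1$ and $\eta_n(x)\leq\delta$, where $0<\delta\leq2K_1$. Then the set
$$\{z\in\C/\Z:\ |\Im z|\leq c\sqrt\delta,\ u_n(x+z)<0.95S\}$$
is covered by discs of total diameter at most $\exp(-\gamma S-\delta^{-1/2})$. In particular,
\begin{equation}\label{pbound}
p_n(x)\leq e^{-\gamma S}\exp\big(-\eta_n(x)^{-1/2}\big)\leq2e^{-\gamma S}\eta_n(x).
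\end{equation}
\end{lemma}

\begin{proof}
Write $u(z)=u_n(x+z)$, $\ell=\ell_n(x)$ and $r=\frac\rho4\sqrt{\delta/2K_1}$. Consider harmonic measure in the annulus $0<\Im z<\rho/2$, seen from a point at height $r$. It has density at most $C/r$ on the real circle and gives mass $2r/\rho$ to the other circle. So at height $r$,
$$u-\ell\leq C\delta/r+2K_1r/\rho\leq C\sqrt\delta.$$
The same holds at height $-r$, and hence on $|\Im z|\leq r$.

Cover $\T$ by $O(1/r)$ arcs of length $r/10$. Each arc contains a point $\theta_0$ with $u(\theta_0)\geq\ell-10\delta/r\geq\ell-C\sqrt\delta$. Choose unit vectors $a,b$ so that $\varphi(z)=b^*A_n(x+z)a$ satisfies $\ln|\varphi(\theta_0)|=nu(\theta_0)$. Then $\ln|\varphi|\leq\ln|\varphi(\theta_0)|+Y$ on $|z-\theta_0|\leq r$, with $Y=Cn\sqrt\delta$.

Under this condition, Cartan's estimate \cite[Lecture 11]{levin} says that, for small $\varepsilon>0$,
$$\ln|\varphi(z)|\geq\ln|\varphi(\theta_0)|-Y\ln(15e^3/\varepsilon)$$
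on $|z-\theta_0|\leq r/6$, outside discs of total radius $\varepsilon r/6$. For $\varepsilon=Ce^{-cS/\sqrt\delta}$, the right side is at least $0.95nS$. The discs $|z-\theta_0|\leq r/6$ cover the strip $|\Im z|\leq r/10$, so the exceptional discs have total diameter at most $Ce^{-cS/\sqrt\delta}$. Since $\delta\leq2K_1$ and $S$ is large, this gives the claim.
\end{proof}

\subsection{\textbf{The loss between two scales}}
For $m\leq N$, let
$$\bar u_{m,N}(x)=\frac mN\sum_{0\leq k<N/m}u_m(T^{km}x),\qquad\Delta_{m,N}(x)=\int_\T(\bar u_{m,N}-u_N)(x+\theta)\,d\theta.$$
The last integrand is nonnegative. Therefore
\begin{equation}\label{inherit}
\begin{split}
\eta_N(x)&\leq\Big\|\bar u_{m,N}(x+\cdot)-\int_\T\bar u_{m,N}(x+\theta)\,d\theta\Big\|_{L^1}+2\Delta_{m,N}(x)\\
&\leq\frac mN\sum_{0\leq k<N/m}\eta_m(T^{km}x)+2\Delta_{m,N}(x).
\end{split}
\end{equation}
For $m\leq M\leq N$, we also have
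\begin{equation}\label{add}
\Delta_{m,N}(x)=\Delta_{M,N}(x)+\frac MN\sum_{0\leq k<N/M}\Delta_{m,M}(T^{kM}x).
\end{equation}
For $2\leq n\leq N$, call $\frac n2\Z\cap[0,N-n]$ the \emph{$n$-grid}. With $j$ running over this grid, put
$$P_n(x,N)=\frac nN\sum_jp_n(T^jx),\qquad H_n(x,N)=\frac nN\sum_j\eta_n(T^jx).$$

\begin{lemma}\label{loss}
For $2\leq m'\leq m\leq N$,
$$\Delta_{m,N}(x)\leq CS\Big(\frac{m'}m+\sum_{m'\leq n\leq N/2}P_n(x,N)\Big).$$
\end{lemma}

\begin{proof}
Consider the functions of $\theta$ given by
$$w_n(j)=n\big[u_n(T^{j-n}x+\theta)+u_n(T^jx+\theta)-2u_{2n}(T^{j-n}x+\theta)\big]\in[0,2nS].$$
Let $n(j)$ be the largest scale dividing $j$. Repeated bisection of $[0,N)$ gives
$$N(\bar u_{m,N}-u_N)(x+\theta)=\sum_{j\in m\Z\cap(0,N)}w_{n(j)}(j).$$
The interval $[j-2n,j+2n)$ consists of four blocks of length $n$, which form three neighboring pairs. If $u\geq0.95S$ for all seven of these blocks, then Lemma \ref{ap} gives $w_{2n}(j)=w_n(j)+O(e^{-0.9nS})$. Hence
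$$\int w_{2n}(j)\leq\int w_n(j)+Ce^{-0.9nS}+4nS\sum p,$$
where the sum runs over the seven blocks. We iterate this from $n=m'$ to $n=n(j)/2$, starting with $\int w_{m'}(j)\leq2m'S$, and then sum over the fewer than $N/m$ points $j$. For a given $n$, only points $j\in2n\Z$ contribute. So each block is counted a bounded number of times, and it lies on the $n$-grid or on the $2n$-grid, with $2n\leq N/2$.
\end{proof}

Note that the right side involves only blocks of length less than $N$.

\section{\textbf{Fast and slow orbits}}

\subsection{\textbf{Polynomial sequences}}
Let $f(j)=\sum_{l=0}^da_l\binom jl$ with real $a_l$, and let $0<\delta\leq\frac12$. We use Weyl's inequality in the following form \cite[Proposition 4.3]{greentao}. If $|\sum_{0\leq j<N}e^{2\pi if(j)}|\geq\delta N$, then there is an integer $q$ with
\begin{equation}\label{weyl}
1\leq q\leq\delta^{-C},\qquad\|qa_l\|\leq\delta^{-C}N^{-l}\quad(1\leq l\leq d).
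\end{equation}
The next two lemmas hold for all sufficiently large $D$, and we fix one such $D\geq d$. The first is a variant of \cite[Lemma 4.5]{greentao} that includes the constant term.

\begin{lemma}\label{recur}
Suppose that $0<\varepsilon\leq\delta/10$, that $N\geq\delta^{-D}$, and that $\|f(j)\|\leq\varepsilon$ for at least $\delta N$ integers $j\in[0,N)$. Then there is $1\leq q\leq\delta^{-D}$ such that $\|qa_l\|\leq\varepsilon\delta^{-D}N^{-l}$ for $0\leq l\leq d$.
\end{lemma}

\begin{proof}
By the Erd\H os--Tur\'an inequality, the exponential sum of $kf$ has modulus at least $c\delta^2N$ for some $1\leq k\leq C/\delta$. By \eqref{weyl}, there is then $q\leq\delta^{-C}$ with $qf(j)\equiv G(j/N)\pmod1$, where $G$ is a real polynomial of degree at most $d$ and $|G|\leq\delta^{-C}$ on $[0,1]$.

By the pigeonhole principle, $G(j/N)$ is within $q\varepsilon$ of one and the same integer $k_0$ for at least $\delta^CN$ values of $j$. Among them there are $d+1$ values at mutual distance at least $\delta^{C}N$, with a larger $C$. By Lagrange interpolation, all coefficients of $G-k_0$ are at most $\varepsilon\delta^{-C}$ in modulus. Finally, $qa_l$ is congruent to the $l$th difference of $j\mapsto G(j/N)-k_0$ at $0$.
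\end{proof}

The second lemma says that $u_m$ has polynomial complexity. It follows the semialgebraic method of \cite{bg,bourgainbook}.

\begin{lemma}\label{complexity}
Let $m\geq S$, $R\geq1$ and $1\leq k\leq d+1$. Let $\Gamma:\R^k\to\R^{d+1}$ be a polynomial map of degree at most $d$, whose nonconstant terms have coefficients of modulus at most $R$. Divide $[0,1]^k$ into $J^k$ equal cubes. Then the average over the cubes of the oscillation of $u_m\circ\Gamma$ is at most $C/m+(mR)^D/J$.
\end{lemma}

\begin{proof}
Let $F\geq2$ be the sum of the squared moduli of the entries of $A_m\circ\Gamma$. By \eqref{orbit}, $F$ extends holomorphically to the complex $(mR)^{-C}$-neighborhood of $[0,1]^k$, where it is bounded by $4e^{2mS}\leq4e^{2m^2}$. Truncating its Chebyshev series, we get a real polynomial $G$ of degree at most $(mR)^C$ with $|F-G|\leq1$ on $[0,1]^k$. The function $\frac1{2m}\ln G$ takes values in $[0,2S]$ and differs from $u_m\circ\Gamma$ by $O(1/m)$. We may assume that $G$ is not constant.

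By Wongkew's theorem \cite{wongkew}, the part of $[0,1]^k$ within distance $\sqrt k/J$ of a level set of $G$ has volume at most $C(\deg G)^k/J$. This bounds the proportion of cubes on which $\frac1{2m}\ln G$ takes any given value. Integrating over that value gives the claim.
\end{proof}

\subsection{\textbf{Slow orbits}}

\begin{definition}
A point $x$ is \emph{$N$-slow} if there is an integer $1\leq q\leq N^{1/20}$ with $\|qx_{d-1-l}\|\leq N^{-l}$ for $1\leq l\leq d-1$. Otherwise it is \emph{$N$-fast}.
\end{definition}

If $x$ is $N$-slow, we fix a decomposition $x=r+\xi$ with $r\in\T^{d+1}$ and $\xi\in\R^{d+1}$, where
$$qr=0,\qquad r_{d-1}=r_d=0,\qquad|\xi_{d-1-l}|\leq N^{-l}\quad(1\leq l\leq d-1).$$
We then replace $q$ by the order of $r$, and say that $x$ is \emph{$N$-slow of order $q$}. Put $Q=d!\,q$. Since $q$ divides $\binom Ql$ for $1\leq l\leq d$, we have $T^Qr=r$. For $0\leq j,j'\leq2N$, formula \eqref{orbit} gives
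\begin{equation}\label{drift}
|\xi_i(j)|\leq\frac CN\quad(i\leq d-2),\qquad|\xi_i(j)-\xi_i(j')|\leq C\frac{|j-j'|}N\quad(i\leq d-1).
\end{equation}
So the fibers visited by the orbit are almost periodic with period $Q$. There is no restriction on the motion inside the fibers.

\begin{lemma}\label{slowfast}
Let $x$ be $N$-slow of order $q$, and let $n\leq N$ be a large scale with $n^{1/20}<q\leq n^{1/2}$. Then $T^jx$ is $n$-fast for all $0\leq j\leq N$.
\end{lemma}

\begin{proof}
The map $T$ induces an automorphism in the coordinates $0,\dots,d-2$. So, by \eqref{drift}, the point $(x_0(j),\dots,x_{d-2}(j))$ is within $C/N$ of a point of order exactly $q$. If $T^jx$ were $n$-slow, it would also be within $1/n$ of a point of order $q'\leq n^{1/20}<q$. These two rational points are distinct, so their distance is at least $1/(qq')\geq n^{-11/20}$. This is impossible for large $n$.
\end{proof}

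\subsection{\textbf{Fast orbits}}
A fast orbit need not be equidistributed in $\T^d$. However, it always averages out the last coordinate.

\begin{lemma}\label{equi}
There is $\sigma\in(0,\frac12)$ such that, if $x$ is $N$-fast and $S\leq m\leq N^\sigma$, then the function $\theta\mapsto\bar u_{m,N}(x+\theta)$ has oscillation at most $CS/m$ on $\T$.
\end{lemma}

\begin{proof}
Let $h_{-1}=1$, and for $0\leq i\leq d-1$ let
$$h_i=\min_{q\geq1}\max\big(q,\ N\|qx_i\|,\ N^2\|qx_{i-1}\|,\ \dots,\ N^{i+1}\|qx_0\|\big).$$
Since $x$ is fast, $h_{d-1}>N^{1/20}$. We will choose a small $c_1>0$, and then a much smaller $\omega>0$. Let $i\geq0$ be the least index such that
$$h_i>R:=N^{\omega^{d-1-i}/20}.$$
Then $h_{i-1}\leq R^\omega$. We set $\sigma=\omega^d/20$, so that also $m\leq R^\omega$.

Let $q$ attain the minimum in $h_{i-1}$, with $q=1$ if $i=0$, and let $\tilde Q=d!\,qm$. Split each of $x_0,\dots,x_{i-1}$ into the nearest multiple of $1/q$ and a remainder. By \eqref{orbit}, for $j\equiv b\pmod{\tilde Q}$ we have
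$$(x_0(j),\dots,x_i(j))\equiv\Gamma_b(j/N)\pmod1,$$
where $\Gamma_b$ is a polynomial curve whose nonconstant terms have coefficients $O(R^\omega)$.

We claim that the remaining coordinates are equidistributed. Consider a phase
$$f(j)=\frac{kj}N+\frac{k'j}{\tilde Q}+\sum_{s>i}k_sx_s(j),\qquad|k|,|k_s|\leq R^{c_1},\quad0\leq k'<\tilde Q,$$
whose integer coefficients are not all zero. We show that
\begin{equation}\label{char}
\Big|\sum_{0\leq j<N}e^{2\pi if(j)}\Big|\leq R^{-c_1}N.
\end{equation}
If all $k_s$ vanish, this is a geometric sum of modulus at most $\tilde Q$. Otherwise, let $t>i$ be the largest index with $k_t\neq0$. If \eqref{char} fails, then \eqref{weyl} gives a positive multiple $q'\leq R^{Cc_1}$ of $\tilde Q$ with
$$\Big\|q'\Big(k_tx_{t-l}+\sum_{i<s<t}k_sx_{s-l}\Big)\Big\|\leq R^{Cc_1}N^{-l},\qquad1\leq l\leq t.$$
Here coordinates with negative index are zero. The system is triangular. Solving it for $l=t,t-1,\dots,1$, we get $\|q'k_t^dx_s\|\leq R^{Cc_1}N^{-(t-s)}$ for all $s<t$. Since $t\geq i+1$, this gives $h_i\leq R^{Cc_1}$, which is false for small $c_1$. This proves \eqref{char}.

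Now consider the points $(j/N,x_{i+1}(j),\dots,x_d(j))$ with $0\leq j<N$ and $j\equiv b\pmod{\tilde Q}$. By \eqref{char} and the Erd\H os--Tur\'an--Koksma inequality, the number of these points in any box $\mathcal B\subset[0,1)^{d-i+1}$ is $N(|\mathcal B|/\tilde Q+O(R^{-c_1/2}))$. Apply Lemma \ref{complexity} to the maps $(s,y)\mapsto(\Gamma_b(s),y)+\theta$, with $J=\lfloor R^{c_1/(4d+4)}\rfloor$, and sum over the residues $b$ divisible by $m$. We find that $\bar u_{m,N}(x+\theta)$ differs from
$$\frac m{\tilde Q}\sum_{m\mid b}\iint u_m\big((\Gamma_b(s),y)+\theta\big)\,ds\,dy$$
by at most
$$C/m+CR^{2D\omega}/J+CS\tilde QJ^{d+1}R^{-c_1/2}.$$
For small $\omega$, this error is at most $CS/m$. The integrals do not depend on $\theta$, because $y$ includes the last coordinate.
\end{proof}

\section{\textbf{Uniformly positive Lyapunov exponents}}

The proof of Theorem B is an induction on scales, carried out on all fibers at once. The strategy is as follows.
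\begin{enumerate}
\item A lower bound for $\ell_n$ on every fiber makes Lemma \ref{cartan} available. The loss at the next scale is then very small whenever $\eta_n$ is small.
\item On a fast orbit, Lemma \ref{equi} makes $\eta_N$ small. This part follows the scheme of \cite{bgs}.
\item An orbit may stay slow for arbitrarily many scales, and then the errors cannot be summed. Instead we find a complex height at which a long product has an invariant cone, and return to the real circle by convexity. Over rotations, this use of complex heights goes back to \cite{sorets} and is developed in \cite{avila,zhang}.
\item On a slow orbit which rotates the fibers in a nonresonant way, the almost invariance \eqref{almost} makes $\eta_N$ small, as it does for rotations \cite{bg,bj}. This is the input needed in (2).
\end{enumerate}

Let $n_0$ be the largest power of $4$ not exceeding $e^{\gamma S/10}$. Any fixed positive power of $n_0$ exceeds any fixed power of $S$ when $S$ is large, and we use this without comment. Put
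$$\nu=\frac1{4D+4},\qquad\tau=\frac\nu{30D},\qquad\kappa=\frac\tau{5D},\qquad\beta=\frac{\sigma\tau}5 .$$
Call $x$ \emph{$n$-resonant} if $\|kx_{d-1}\|<n^{-3D\tau}$ for some integer $1\leq k\leq n^\tau$. Call $N$ \emph{admissible} if $\ell_n(x)\geq S-K_1$ for all $x$ and all scales $n<N$. In that case, Lemma \ref{cartan} applies to every block of length $n<N$, and in particular $p_n\leq n_0^{-10}$.

\subsection{\textbf{The inductive estimates}}

\begin{proposition}\label{main}
Let $N$ be admissible.
\begin{enumerate}
\item[(a)] Let $N\geq n_0^\kappa$, let $x$ be $N$-fast, and let $m$ be the largest power of $4$ not exceeding $N^\sigma$. Then $\Delta_{m,N}(x)\leq N^{-\beta}$ and $\eta_N(x)\leq N^{-\beta}$.
\item[(b)] Let $x$ be $N$-slow of order $q\geq n_0^\kappa$, and let $m$ be the largest power of $4$ not exceeding $q^{10}$. Then $\Delta_{m,N}(x)\leq m^{-1/3}$ and $\eta_N(x)\leq m^{-\beta/4}$.
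\item[(c)] Let $N\geq4n_0$, let $x$ be $N$-slow of order $q<n_0^\kappa$, and let $m=n_0$. Then $\Delta_{m,N}(x)\leq m^{-1/3}$.
\item[(d)] If $N\geq n_0$ and $x$ is not $N$-resonant, then $\eta_N(x)\leq N^{-\kappa\beta}$.
\end{enumerate}
\end{proposition}

Scales below an admissible scale are admissible. So we may assume, by induction, that the proposition holds at all scales smaller than $N$.

\begin{proof}[Proof of (a)]
We claim that $P_n(x,N)\leq Cn^{-\tau/2}$ for $\sqrt m\leq n\leq N/2$. For $n<n_0$, this follows from $p_n\leq n_0^{-10}$. So let $n\geq n_0$.

The point $T^jx$ is $n$-resonant for at most $n^{-\tau}N$ values of $j\in[0,N)$. Otherwise a single $k\leq n^\tau$ would be responsible for $n^{-2\tau}N$ of them. Lemma \ref{recur}, applied to $kx_{d-1}(j)$, would then give $q\leq n^{2D\tau}$ with $\|qkx_{d-1-l}\|\leq N^{-l}$ for $1\leq l\leq d-1$. Since $qk\leq N^{1/20}$, the point $x$ would be $N$-slow.

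To each $j$ in the $n$-grid, attach the interval $[j,j+n^{1-\tau/2})$. These intervals are disjoint and lie in $[0,N)$. Hence at most $n^{-\tau/2}N/n$ of them consist entirely of resonant times. For every other grid point, (d) at scale $n$ and \eqref{almost} give
$$\eta_n(T^jx)\leq n^{-\kappa\beta}+4Sn^{-\tau/2},$$
and then $p_n(T^jx)\leq1/n$ by \eqref{pbound}. This proves the claim.

Lemma \ref{loss} with $m'=\sqrt m$ now gives $\Delta_{m,N}(x)\leq CSm^{-\tau/4}$. By the first inequality in \eqref{inherit} and Lemma \ref{equi}, we also get $\eta_N(x)\leq CSm^{-\tau/4}$. Finally, $CSm^{-\tau/4}\leq N^{-\beta}$.
\end{proof}

\begin{proof}[Proof of (b) and (c)]
Let $\delta=m^{-\beta/4}$ in case (b), and $\delta=2K_1$ in case (c). In both cases $2m<N$ and $Q\leq Cm^{1/10}$. Lemma \ref{cartan} gives the following fact.
\begin{itemize}
\item[$(*)$] If a block has length less than $N$ and $\eta\leq\delta$, then the part of the strip $|\Im z|\leq1/m$ where $u<0.95S$ is covered by discs of total diameter at most $m^{-10}$.
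\end{itemize}
In case (c), the condition $\eta\leq\delta$ holds for every block of length less than $N$. In case (b), we verify it along the way.

\step1 \emph{Short blocks.} In case (b), Lemma \ref{slowfast} shows that $T^jx$ is $n$-fast for $\sqrt m\leq n\leq2m$ and $0\leq j\leq N$. So (a) gives
\begin{equation}\label{short}
\eta_n(T^jx)\leq\delta^2,\qquad\sqrt m\leq n\leq2m,\quad0\leq j\leq N.
\end{equation}
Thus $(*)$ applies to these blocks in both cases. Lemma \ref{loss} with $m'=\sqrt m$ gives
\begin{equation}\label{pair}
\Delta_{m,2m}(T^jx)\leq CSm^{-1/2},\qquad0\leq j\leq N-2m.
\end{equation}

\step2 \emph{A complex height.} Let $M$ be the largest scale not exceeding $\max(m,Ne^{-3mS})$. We show that
\begin{equation}\label{long}
\Delta_{m,n}(T^jx)\leq CSm^{-1/2},\qquad m\leq n\leq M,\quad0\leq j\leq N-n.
\end{equation}
We may assume $n>2m$. Put $x^{(k)}=T^{j+km}x$ for $0\leq k<n/m$. By $(*)$ and the inequality $2Qm^{-10}<1/m$, there is a height $y\in(0,1/m)$ such that
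$$u_m(x^{(k)}+z)\geq0.95S,\qquad u_{2m}(x^{(k)}+z)\geq0.95S$$
whenever $\Im z=y$ and $k<Q$.

For a general $k$, let $k'$ be its remainder modulo $Q$. By \eqref{drift} and $T^Qr=r$, there is a real $\theta_k$ such that $x^{(k)}$ is within $Ce^{-3mS}$ of $x^{(k')}+\theta_k$. By the Cauchy estimates, $A_m$ and $A_{2m}$ have Lipschitz constant at most $Cm^{d+1}e^{2mS}$ at height $y$. So their values at these two points differ by at most $1$. The circle $\Im z=y$ is invariant under translation by $\theta_k$. Hence, on this circle, $u_m(x^{(k)}+z)$ and $u_{2m}(x^{(k)}+z)$ are at least $0.9S$ for all $k$.

Lemma \ref{ap} now gives, for $\Im z=y$,
$$(\bar u_{m,n}-u_n)(T^jx+z)=\frac{2m}n\sum_{k=0}^{n/m-2}(\bar u_{m,2m}-u_{2m})(x^{(k)}+z)+O(e^{-0.9mS}).$$
We integrate over the circle and move each term to the real circle by \eqref{convex}. The total cost is $O(S/m)$. So \eqref{long} follows from \eqref{pair}.

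In case (b), it follows from \eqref{inherit}, \eqref{short} and \eqref{long} that $\eta\leq\delta/2$ for every block inside $[0,N)$ whose length lies in $[\sqrt m,M]$.

\step3 \emph{The remaining scales.} There are at most $CmS$ scales between $M/\sqrt m$ and $N$. Let $M<n\leq N$. Suppose that $\eta\leq\delta$ for all blocks inside $[0,N)$ with length in $[\sqrt m,n/2]$. Then $(*)$ and Lemma \ref{loss}, with the scales $M/\sqrt m\leq M\leq n$, give
$$\Delta_{M,n}(T^jx)\leq CS(m^{-1/2}+mS\cdot m^{-10})\leq CSm^{-1/2},\qquad0\leq j\leq N-n.$$
In case (b), \eqref{inherit} then gives $\eta_n(T^jx)\leq\delta/2+CSm^{-1/2}\leq\delta$. By induction on $n$, these bounds hold up to $n=N$. Finally, \eqref{add} and \eqref{long} give $\Delta_{m,N}(x)\leq CSm^{-1/2}\leq m^{-1/3}$.
\end{proof}

\begin{proof}[Proof of (d)]
If $x$ is $N$-fast, we use (a). If $x$ is $N$-slow of order $q\geq N^\kappa$, we use (b). So let $x$ be $N$-slow of order $q<N^\kappa$, and let $m$ be the largest power of $4$ not exceeding $N^\nu$.

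\step1 \emph{Most times are nonresonant.} Call $j\in[0,N)$ exceptional if
$$\|kQx_{d-1}(j)\|\leq N^{-6D\tau}\quad\text{for some }1\leq k\leq N^\kappa.$$
There are at most $N^{1-\kappa}$ exceptional times. Otherwise Lemma \ref{recur}, with $\delta=N^{-2\kappa}$ and $l=0$, gives $k\leq N^\kappa$ and $q'\leq N^{2D\kappa}$ such that
$$\|q'kQx_{d-1}\|\leq N^{-6D\tau+2D\kappa}<N^{-3D\tau}.$$
Since $q'kQ\leq N^\tau$, the point $x$ would be $N$-resonant.

\step2 \emph{Short blocks.} Let $\sqrt m\leq n\leq m$. Put $\varphi_j(\theta)=u_n(T^jx+\theta)$ and $t_j=x_d(j+Q)-x_d(j)$. By \eqref{drift} and $T^Qr=r$,
$$t_j\equiv Qx_{d-1}(j)+O(Q^d/N)\pmod1.$$
For $j\equiv b\pmod Q$, we can write $(x_0(j),\dots,x_{d-1}(j))\equiv\Gamma_b(j/N)$, where $\Gamma_b$ is a polynomial curve with bounded coefficients. Then
$$\|\varphi_j(\cdot+t_j)-\varphi_{j+Q}\|_{L^1}=\int_\T\Big|u_n\Big(\Gamma_b\big(\tfrac jN\big),\theta\Big)-u_n\Big(\Gamma_b\big(\tfrac{j+Q}N\big),\theta\Big)\Big|\,d\theta.$$
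For each $b$ and $\theta$, apply Lemma \ref{complexity} with $k=1$ and $J=\lfloor\sqrt N\rfloor$. The average oscillation is $O(1/n)$, because $n^{D+1}\leq N^{1/4}$. The points $j/N$ and $(j+Q)/N$ lie in the same interval of the partition, except for a proportion $O(Q/\sqrt N)$ of the times $j$. Also, $|\varphi_{j+Q}-\varphi_j|\leq2SQ/n$ by \eqref{almost}. Therefore
$$\frac1N\sum_{0\leq j<N}\|\varphi_j(\cdot+t_j)-\varphi_j\|_{L^1}\leq CSQ/n.$$

If $j$ is not exceptional and $0<|k|\leq N^\kappa$, then $|e^{2\pi ikt_j}-1|\geq N^{-6D\tau}$. Hence
$$|\hat\varphi_j(k)|\leq N^{6D\tau}\|\varphi_j(\cdot+t_j)-\varphi_j\|_{L^1}.$$
The modes with $|k|>N^\kappa$ contribute $O(SN^{-\kappa/2})$ in $L^2$. Since $6D\tau=\nu/5$ and $n\geq\frac12N^{\nu/2}$, we obtain
$$\frac1N\sum_{0\leq j<N}\eta_n(T^jx)\leq CS\big(N^{\kappa+6D\tau}Q/n+N^{-\kappa/2}\big)\leq CSN^{-\kappa/2}.$$
For each $j$ in the $n$-grid, use \eqref{almost} to compare $\eta_n(T^jx)$ with its average over the $\lceil nN^{-\kappa/4}\rceil$ times starting at $j$. This gives
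\begin{equation}\label{seed}
H_n(x,N)\leq CSN^{-\kappa/4},\qquad\sqrt m\leq n\leq m.
\end{equation}

\step3 \emph{Long blocks.} Let $2m\leq n\leq N$. Apply \eqref{inherit} and Lemma \ref{loss}, with $m'=\sqrt m$, to each block of the $n$-grid, and sum. These blocks cover $[0,N)$ at most twice. With the linear bound in \eqref{pbound}, we get
$$H_n(x,N)\leq CSN^{-\kappa/4}+\zeta\sum_{\sqrt m\leq n'<n}H_{n'}(x,N),\qquad\zeta=CSe^{-\gamma S}.$$
By \eqref{seed}, this also holds for $\sqrt m\leq n\leq m$. The discrete Gronwall inequality gives
$$\eta_N(x)=H_N(x,N)\leq CSN^{-\kappa/4}(1+\zeta)^{\log_2N}.$$
Since $\zeta\to0$ as $S\to\infty$, this is at most $N^{-\kappa/5}\leq N^{-\kappa\beta}$.
\end{proof}

\subsection{\textbf{Proof of Theorem B}}
Put
$$\Lambda_N(x)=\frac1N\sum_{0\leq j<N}g(T^jx),\qquad\mathcal E_N=\sup_x|\ell_N(x)-\Lambda_N(x)|.$$

\step1 \emph{Initial scales.} By \eqref{hyp}, the functions $\ell_1$, $\ell_2$ and $g$ take values in $[S-2K,S]$. So $p_1,p_2\leq n_0^{-10}$. For $n\leq2n_0$, Lemma \ref{ap} therefore applies to the $n$ factors of $A_n(x+\theta)$, for all $\theta$ outside a set of measure $4n_0^{-9}$. Integration gives
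$$n\ell_n(x)=\ell_1(x)+\sum_{j=0}^{n-2}g(T^jx)+O(nSn_0^{-9}).$$
Hence $\mathcal E_n\leq2K/n+1/n_0$ for $n\leq2n_0$.

\step2 \emph{All scales.} Let $n_1=n_0^{\sigma\kappa}$. We show that, for $N\geq n_1$,
\begin{equation}\label{final}
\mathcal E_N\leq\frac{2K+1}{n_1}+\sum_{n_1\leq m<N}m^{-\beta}.
\end{equation}
The right side is at most $e^{-cS}$, so this proves part (1).

Step 1 covers $N\leq2n_0$. Let $N\geq4n_0$, and assume \eqref{final} at smaller scales. Then $\mathcal E_n\leq2K+1$ for all $n<N$, so $N$ is admissible. For each $x$, one of the cases (a), (b), (c) of Proposition \ref{main} applies. It gives a scale $m\in[n_1,N)$ with $\Delta_{m,N}(x)\leq m^{-\beta}$. Now $\Lambda_N(x)$ is the average of the numbers $\Lambda_m(T^{km}x)$, and so
$$|\ell_N(x)-\Lambda_N(x)|\leq\mathcal E_m+m^{-\beta}.$$
This gives \eqref{final}. We have also shown that every scale is admissible.

\step3 \emph{Continuity.} Let $q(M,\alpha)$ be the least denominator of a rational number within $1/M$ of $\alpha$. Suppose that $M\geq2n_0$ and $q(M,\alpha)\geq n_0^\kappa$. For $N>M$, every $N$-slow point has order at least $q(M,\alpha)$. So the scale $m$ in Step 2 is at least
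$$m_*=\tfrac14\min\big(M^\sigma,\ q(M,\alpha)^{10}\big).$$
If $m\leq M$, then $\Delta_{M,N}(x)\leq\Delta_{m,N}(x)$ by \eqref{add}. If $m>M$, then \eqref{add} gives $\Delta_{M,N}(x)\leq\Delta_{m,N}(x)+\sup\Delta_{M,m}$. By induction on $N$, we get $\sup\Delta_{M,N}\leq\sum_{m_*\leq m<N}m^{-\beta}$. Integrating and letting $N\to\infty$, we obtain
$$0\leq\int_{\T^d}u_M-L(\alpha,A)\leq Cm_*^{-\beta}.$$
Let $\alpha_0$ be irrational. As $M\to\infty$, we have $q(M,\alpha)\to\infty$ uniformly for $|\alpha-\alpha_0|\leq1/M$, while $n_0$ stays bounded for $S\leq S_1$. Since $\int u_M$ is continuous in $(\alpha,A)$, part (2) follows. \qed

\subsection{\textbf{Proofs of Theorems A and A$'$}}
We use a standard consequence of Cartan's estimate. If $\varphi$ ranges over a compact family of holomorphic functions on a strip around $\T$, none of them identically zero, then
\begin{equation}\label{sublevel}
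\big|\{\theta\in\T:|\varphi(\theta)|<\varepsilon\}\big|\leq C\varepsilon^c,\qquad\text{and hence}\qquad\big\|\ln|\varphi|\big\|_{L^2(\T)}\leq C.
\end{equation}
In this subsection, constants depend on the family.

For Theorem A, put $t=E/\lambda$, $f=(t-v)/(1+|t|)$ and $\mu=\lambda(1+|t|)$. Take the restrictions of $f$ to all fibers, for all $t$ with $\operatorname{dist}(t,\CF(v))\geq\epsilon$. Together with the constants $\pm1$, they form a family as above. For a suitable $\rho$, the first condition in \eqref{hyp} holds with $S=\ln\mu+C$. Moreover,
$$\|A\|=\mu|f|+O(1),\qquad\|A_2\|=\mu^2|f|\,|f\circ T|+O(\mu).$$
On each fiber, both $|f|$ and $|f\circ T|$ exceed $\mu^{-1/4}$ outside a set of measure $C\mu^{-c}$. On that set we use $0\leq\ln\|A_n\|\leq nS$ and the $L^2$ bound in \eqref{sublevel}. It follows that, uniformly in $x$ and $\alpha$,
$$\ell_1(x)=\int_\T\ln|\mu f(x+\theta)|\,d\theta+O(\mu^{-c}),\qquad2\ell_2(x)=\ell_1(x)+\ell_1(Tx)+O(\mu^{-c}).$$
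So \eqref{hyp} holds with $K=K(v,\epsilon)$, and $\int g=\int\ln|E-\lambda v|+O(\lambda^{-c})$. Theorem A now follows from Theorem B.

For Theorem A$'$, put $\mu=(1-\lambda^2)^{-1/2}$ and $f=Ev\circ T+v$. The cocycle extends holomorphically once we write $\bar v$ as $1/v$, and we may again take $S=\ln\mu+C$. On $\T^d$,
$$A=\mu\binom1{-v}\begin{pmatrix}\sqrt E&-\bar v/\sqrt E\end{pmatrix}+O(\mu^{-1}).$$
Hence $\|A\|=2\mu+O(\mu^{-1})$ and $\|A_2\|=2\mu^2|f|+O(1)$. For $(\alpha,E)\in\CC$, the restrictions of $f$ to the fibers satisfy \eqref{sublevel}. As before, we get \eqref{hyp} with $K=K(v,\CC)$, and $\int g=\ln\mu+\int\ln|f|+O(\mu^{-c})$. Theorem B completes the proof. \qed

\section{\textbf{Discussion}}

The second condition in \eqref{hyp} is imposed on every fiber, and the proof needs this. If $E-\lambda v$ is bounded on a whole fiber, then a slow orbit may spend an arbitrarily long time near that fiber. The corresponding block can be small for all $\theta$, and Lemma \ref{cartan} says nothing about it. Our estimates then do not exclude a cancellation between the long products on its two sides. We do not know whether Corollary \ref{cor} holds for every nonconstant analytic potential. For $d=2$, what remains is the range of $E/\lambda$ near finitely many values.

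The skew-shift enters through the following feature of its triangular form: an orbit segment either averages out the last coordinate, or visits an almost periodic sequence of fibers. On a general nilmanifold there are intermediate cases, in which the dependence on the central coordinate survives while the other coordinates move quickly. It would be interesting to know whether Theorem B holds for all nilsystems, or even for circle extensions of arbitrary systems.

\end{document}
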